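\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\Acc}{\mathsf{Acc}}
\newcommand{\St}{\mathsf{Star}}
\newcommand{\col}{\mathsf{col}}
\newcommand{\tail}{\mathsf{tail}}
\newcommand{\sgn}{\mathsf{sgn}}
\newcommand{\Enc}{\mathsf{Enc}}
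\newcommand{\XOR}{\textsf{XOR}}

\title{Parallel Repetition for $k$-Player \XOR{} Games\\ at a Polynomial Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a $k$-\XOR{} game $\cG$, a tuple of questions $(x_1,\dots,x_k)$ is drawn from a distribution $\mu$, each of $k$ players answers one question with an element of a finite Abelian group, and the answers must add up to a target $t(x_1,\dots,x_k)$.

We prove that if $\cG$ has value at most $1-\eps$ and $\mu$ is supported on $q$ tuples, then the $n$-fold repetition satisfies $\val(\cG^{\otimes n})\le\exp(-c_k\eps n/q^{C_k})$, where $c_k,C_k>0$ depend only on $k$. Nothing is assumed about $\mu$, and the group does not enter the bound. Exponential decay at a rate depending on the game was proved in [Bhangale-Braverman-Khot-Liu-Minzer, STOC 2025] for three players and distributions without $\Z$-embeddings, and in [Braverman-Minzer, 2026] in general. What is new here is that the rate is inverse polynomial. We also show that a polynomial loss is necessary: some $6$-\XOR{} games over $\Z_2$ of value $1-\Omega(1)$ still have value at least $1/3$ after $q^{\Omega(1)}$ repetitions.

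The main step is a reduction, of polynomial cost, to a game in which some $k!$ question tuples already cannot all be won. It uses an approximate agreement protocol from distributed computing.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sec:intro}

A $k$-player game $\cG$ is played between a verifier and $k$ players who may not communicate. The verifier draws a tuple $x=(x_1,\dots,x_k)$ from a distribution $\mu$ on a finite set $\Sigma_1\times\dots\times\Sigma_k$. Player $j$ sees only $x_j$ and replies with an element $f_j(x_j)$ of a finite set $\cA_j$. The players win if the tuple of replies lies in a prescribed set $\Acc(x)$, and their best winning probability is the \emph{value} $\val(\cG)$. In the \emph{$n$-fold parallel repetition} $\cG^{\otimes n}$, the verifier draws $n$ independent tuples. Each player sees their $n$ questions at once and gives $n$ replies, and all $n$ copies must be won.

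For two players, the decay of $\val(\cG^{\otimes n})$ is understood quantitatively. If $\val(\cG)\le 1-\eps$ and answers have $s$ bits, then Raz's theorem~\cite{Raz98}, as sharpened by Holenstein~\cite{Hol09}, gives the bound $\exp(-\Omega(\eps^3n/s))$. For projection games, which include two-player \XOR{} games, Rao~\cite{Rao11} obtained $\exp(-\Omega(\eps^2n))$. We call the coefficient of $n$ in such a bound its \emph{rate}. The rate determines how many repetitions are needed to make the value small.

For $k\ge3$, the only general result for a long time was that the value tends to zero~\cite{Ver96}. Exponential decay was proved for connected games~\cite{DHVY17} and later for the GHZ game~\cite{BKM23}. Bhangale, Braverman, Khot, Liu and Minzer~\cite{BBKLM25} extended the latter result to every $3$-\XOR{} game of value below $1$ whose question distribution has no nontrivial embedding into $(\Z,+)$. Braverman and Minzer~\cite{BM26} recently removed both the assumption on the distribution and the restriction to three players. Exponential decay for all multiplayer games was then proved in~\cite{Gem26}, a manuscript that we know through Mittal's exposition~\cite{Mit26}.

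The theorems of~\cite{BBKLM25,BM26,Mit26} are stated with an unspecified rate $c(\cG)>0$. The proof in~\cite{Mit26}, for instance, applies the Hales--Jewett theorem once for each question, each time to the output of the previous application. According to~\cite{Mit26}, the original proof~\cite{Gem26} avoids that theorem and has better bounds. It is also reported to show that for $k\ge4$ and general predicates, $1/c(\cG)$ can be polynomially large in the number of questions even when $\eps$ and the answer size are constant. To our knowledge, no matching polynomial upper bound on $1/c(\cG)$ has been proved, even for the games of~\cite{BBKLM25}.

\medskip
We prove such a bound for all \XOR{} games with a fixed number of players, and we show that the polynomial loss already occurs among \XOR{} games.

\subsection{\XOR{} Games and Affine Games}

In a \emph{$k$-\XOR{} game}, all answers lie in one finite Abelian group $\cA$, there is a target $t\colon\supp(\mu)\to\cA$, and $\Acc(x)=\{a\in\cA^k: a_1+\dots+a_k=t(x)\}$. Our reductions produce games that check several equations at once, so we work with a larger class.

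\begin{definition}[Affine games]
A game is \emph{affine} if each $\cA_j$ is a finite Abelian group and each $\Acc(x)$ is either empty or a coset of a subgroup of $\cA_1\times\dots\times\cA_k$.
\end{definition}

We use one property of affine games: $\Acc(x)$ is closed under integer combinations whose coefficients sum to $1$.

\subsection{Our Main Results}

\begin{theorem}
\label{thm:main}
For every $k\ge2$ there is $c_k>0$ such that the following holds with $C_k=8k\cdot k!+1$. Let $\cG$ be a $k$-\XOR{} game, or more generally a $k$-player affine game, with $\val(\cG)\le1-\eps$ and $|\supp(\mu)|\le q$, where $q\ge2$. Then for all $n\ge1$,
\[ \val(\cG^{\otimes n})\le\exp\left(-\frac{c_k\,\eps\, n}{q^{C_k}}\right). \]
\end{theorem}

The case $k=3$ contains the main theorem of~\cite{BBKLM25}. The bound depends neither on the answer groups nor on the smallest probability in $\mu$. Since $q$ may be taken to be $\prod_j|\Sigma_j|$, the rate is also inverse polynomial in the number of questions per player. Its linear dependence on $\eps$ is optimal, because $\val(\cG^{\otimes n})\ge\val(\cG)^n$.

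In view of the two-player bounds, one might hope to replace $q^{C_k}$ by a constant, or at least by a power of the question length $\log q$. This is impossible.

\begin{restatable}{theorem}{lowerthm}
\label{thm:lower}
There is an absolute constant $c>0$ such that for every $k\ge6$ and every sufficiently large $q$, some $k$-\XOR{} game $\cG$ over $\Z_2$ with $|\supp(\mu)|\le q$ satisfies $\val(\cG)\le1-c$ and $\val(\cG^{\otimes n})\ge1/3$ for all $n\le q^c$.
\end{restatable}

Thus for fixed $k\ge6$ and fixed small $\eps$, the worst-case number of repetitions needed to bring the value of a $k$-\XOR{} game from $1-\eps$ down to $1/4$ is $q^{\Theta(1)}$. The worst-case rate is likewise $q^{-\Theta(1)}$, since the strategy in Theorem~\ref{thm:lower} can be played on consecutive blocks of copies.

\subsection{Discussion of the Exponent and of General Predicates}

The exponents in the two theorems are far apart, and we do not know whether $C_k$ must grow with $k$. Our lower bound does not cover $3\le k\le5$. When the number of players is unbounded, Theorem~\ref{thm:few} below still gives the rate $\eps/2^{2^{O(q^2)}}$.

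We do not obtain a polynomial rate for general predicates. Both main steps of the proof form signed combinations of winning answers, and we know of no substitute for this operation in an arbitrary game.

\section{Overview of Proof of Theorem~\ref{thm:main}}
\label{sec:overview}

The proof keeps track of a set of questions on which the players must make a mistake.

\begin{definition}[Obstructions]
A \emph{$(q,\beta)$-obstruction} in a game is a set of at most $q$ question tuples, each of probability at least $\beta$, such that no strategy wins on all of them.
\end{definition}

\subsection{The Three Steps}

\subsubsection{Step 1: Gluing Copies of a Game}

Take several copies of a game and glue them along a set of players, sampling the remaining questions independently given those of the glued players. This operation commutes with repetition, and it lowers the value at most to a fixed power. It underlies the constructions of H\k{a}z{\l}a, Holenstein and Rao~\cite{HHR16}, the path trick used in~\cite{BBKLM25}, and the proofs in~\cite{BM26,Mit26}.

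If a sequence of gluings uses $N$ copies in total, then a given question tuple of the new game may have probability exponentially small in $N$. Lemma~\ref{lem:derived} avoids this loss. By conditioning on auxiliary variables while gluing, we give the tuples we need probability inverse polynomial in $N$. It then suffices to count copies.

\subsubsection{Step 2: Reducing to \texorpdfstring{$k!$}{k!} Question Tuples}

\begin{restatable}{theorem}{reducethm}
\label{thm:reduce}
Let $k,q\ge2$, let $\cG$ be a $k$-player affine game with a $(q,\beta)$-obstruction, and put $N=(2q^2)^{k\cdot k!}$. There is an affine game $\cG'$ with a $(k!,\beta N^{-3}/k!)$-obstruction such that $\val(\cG^{\otimes n})^N\le\val((\cG')^{\otimes n})$ for all $n$.
\end{restatable}

This is the main step. The game $\cG'$ has many more players than $\cG$. To build it, view the obstruction as a $k$-partite hypergraph $Q$. For each of the $k!$ orderings of the players we unfold $Q$ into a tree, whose edges are labeled by edges of $Q$. The product $T$ of these trees then has $k!$ labelings. The players of $\cG'$ are the vertices of $T$, and the labelings are its special question tuples.

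To show that they form an obstruction, we assign to each edge $e$ of $Q$ a signed sum of edges of $T$ with total coefficient $1$. Every edge in this sum has $e$ among its $k!$ labels, and after cancellation the vertices in part $j$ depend only on the question $e_j$. A strategy that wins on all $k!$ labelings therefore yields, by taking signed sums of its answers, a strategy that wins on all of $Q$.

The terms of the sum are indexed by the executions of an approximate agreement protocol~\cite{DLPSW86} in the iterated immediate snapshot model~\cite{BG93,HS99}. The cancellation reflects the known fact that these executions subdivide a simplex~\cite{HS99,AR02}; we prove what we need directly. The step is analogous to covering a connected complex by a number of null-homotopic pieces that depends only on its dimension, as in Lusternik--Schnirelmann theory.

\subsubsection{Step 3: Games with a Small Obstruction}

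\begin{restatable}{theorem}{fewthm}
\label{thm:few}
Let $\cG$ be an affine game, with any number of players, that has an $(R,\beta)$-obstruction, where $R\ge2$. Then $\val(\cG^{\otimes n})\le\exp(-\beta n/\Lambda(R))$ for all $n$, where $\Lambda(R)=R^{2^{4R^2+2}}$.
\end{restatable}

It is essential that this bound depends neither on the number of players nor on the answer groups. We start from independent copies of the $R$ tuples and make their answers consistent in $R$ stages. This follows the outline of the partite construction of Ne\v{s}et\v{r}il and R\"odl~\cite{NR79}, as used in~\cite{Mit26}. That argument finds one consistent copy among many by a Ramsey theorem. We instead write down a signed sum of copies that is consistent for every strategy.

\subsection{Combining the Steps}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps>0$. The tuples of probability less than $\eps/q$ have total probability less than $\eps$, so the remaining tuples form a $(q,\eps/q)$-obstruction. Apply Theorem~\ref{thm:reduce}, and then Theorem~\ref{thm:few} to $\cG'$ with $R=k!$. This gives
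\[ \val(\cG^{\otimes n})\le\val((\cG')^{\otimes n})^{1/N}\le\exp\left(-\frac{\eps n}{q\,N^4\,k!\,\Lambda(k!)}\right). \]
Finally, $qN^4=2^{4k\cdot k!}q^{C_k}$.
\end{proof}

\section{Preliminaries}
\label{sec:prelim}

\subsection{General Notation}

We write $[n]=\{1,\dots,n\}$. All hypergraphs are finite and partite, with one part for each player of the game under discussion. An edge $e$ has exactly one vertex $e_j$ in part $j$, called its \emph{$j$-vertex}, and every vertex lies in an edge. A set of question tuples is a hypergraph in this sense. A \emph{homomorphism} is a map on vertices that preserves parts and sends edges to edges. A homomorphism into a set of question tuples is called a \emph{labeling}.

In the product $H\times H'$, part $j$ is the Cartesian product of the two $j$-th parts. Each pair of edges $e,e'$ gives an edge $((e_j,e_j'))_j$. Maps on vertices or edges are extended linearly to formal integer combinations. If $\sigma$ is a combination of edges, then $\partial_j\sigma$ is the combination of vertices obtained by replacing each edge with its $j$-vertex.

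\subsection{Stars and Gadgets}

\begin{definition}[Stars]
Let $U_1,\dots,U_m$ be sets of vertices of $H$, where $m\ge1$. The hypergraph $\St(H;U_1,\dots,U_m)$ consists of copies $0,1,\dots,m$ of $H$, with copy $c$ glued to the \emph{central} copy $0$ along $U_c$. That is, writing $[c,v]$ for the vertex $v$ in copy $c$, we identify $[c,v]$ with $[0,v]$ whenever $v\in U_c$.
\end{definition}

A homomorphism out of this star is the same as a tuple $(\phi_0,\dots,\phi_m)$ of homomorphisms out of $H$ such that $\phi_c=\phi_0$ on $U_c$ for all $c\in[m]$.

\begin{definition}[Gadgets]
A single edge is a \emph{gadget} of height $0$ and cost $1$. If $H$ is a gadget of height $h$ and cost $N$, then $\St(H;U_1,\dots,U_m)$ is a gadget of height $h+1$ and cost $(m+1)N$.
\end{definition}

The product of gadgets of costs $N$ and $N'$ is a gadget of cost $NN'$. Indeed, multiplying by a single edge changes nothing, and $H\times\St(H';U_1,\dots,U_m)$ is the star over $H\times H'$ along the preimages of the sets $U_c$.

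\subsection{Playing a Game on a Gadget}

Let $\cG$ be a game with question distribution $\mu$, and let $\nu$ be a distribution on labelings $\phi\colon H\to\supp(\mu)$. The game $\cG[H,\nu]$ has one player for each vertex of $H$. The verifier draws $\phi\sim\nu$ and sends $\phi(v)$ to $v$. A vertex in part $j$ answers in $\cA_j$, and the players win if the answers on every edge $e$ lie in $\Acc(\phi(e))$. If $\cG$ is affine, then so is $\cG[H,\nu]$.

We need a standard inequality of Sidorenko type; compare~\cite{KT99}.

\begin{lemma}
\label{lem:star}
Let $\cB_1,\dots,\cB_m$ be partitions of a finite probability space $Y$. Sample $y_0$ from $Y$. Then, independently for each $c\in[m]$, sample $y_c$ from $Y$ conditioned on the cell of $\cB_c$ containing $y_0$. For every $S\subseteq Y$,
\[ \Pr[y_0,\dots,y_m\in S]\ge\Pr[S]^{m+1}. \]
\end{lemma}
\begin{proof}
Assume $\alpha=\Pr[S]>0$, and let $g_c=\E[1_S\mid\cB_c]$. Summing over cells shows that $\E[1/g_c\mid S]\le1/\alpha$, so $\E[\log g_c\mid S]\ge\log\alpha$ by Jensen's inequality. The probability in question is $\alpha\,\E[\prod_cg_c\mid S]$, which is at least $\alpha\cdot\alpha^m$ by Jensen's inequality again.
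\end{proof}

\begin{lemma}
\label{lem:derived}
Let $Q$ be a set of question tuples of $\cG$, each of probability at least $\beta$. Let $H$ be a gadget of cost at most $N$, and let $\nu$ be a distribution on labelings $H\to Q$. There is a distribution $\tilde\nu$ on labelings $H\to\supp(\mu)$ such that $\tilde\nu\ge\beta N^{-3}\nu$ pointwise and, for all $n$,
\[ \val(\cG[H,\tilde\nu]^{\otimes n})\ge\val(\cG^{\otimes n})^N. \]
\end{lemma}
\begin{proof}
We may take $N$ to be the cost of $H$. Fix an optimal strategy for $\cG^{\otimes n}$, and let every vertex in part $j$ play as player $j$ does. We construct $\tilde\nu$ by induction on the height, without reference to $n$ or to the strategy, and prove the bound for this way of playing. For a single edge, take $\tilde\nu=\mu$.

Suppose the claim holds for $H$. Let $H'=\St(H;U_1,\dots,U_m)$, and let $\nu'$ be a distribution on labelings $\Phi=(\Phi_0,\dots,\Phi_m)\colon H'\to Q$. Draw $\Phi\sim\nu'$ and an independent index $c\in\{0,\dots,m\}$, which equals $0$ with probability $1/(m^2+1)$ and each other value with probability $m/(m^2+1)$. Let $\nu$ be the law of $\Phi_c$. The induction hypothesis gives a distribution $\tilde\nu=\gamma\nu+(1-\gamma)\nu''$, where $\gamma=\beta N^{-3}$ and $\nu''$ is some distribution.

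Define a probability space $Y$ as follows. With probability $\gamma$, a point $y$ is a pair $(\Phi,c)$ drawn as above, and we put $\ell(y)=\Phi_c$. Otherwise $y$ is a labeling drawn from $\nu''$, and $\ell(y)=y$. Thus $\ell(y)$ has law $\tilde\nu$. For $c\in[m]$, the partition $\cB_c$ has the cells $\{(\Phi,0),(\Phi,c)\}$, and all its other cells are singletons.

Sample $y_0,\dots,y_m$ as in Lemma~\ref{lem:star}. Since $\ell(y_c)$ and $\ell(y_0)$ agree on $U_c$, the tuple $(\ell(y_0),\dots,\ell(y_m))$ is a labeling of $H'$. Let $\tilde\nu'$ be its law. Considering the event that $y_c=(\Phi,c)$ for every $c$, we get
\[ \tilde\nu'(\Phi)\ge\frac{\gamma\nu'(\Phi)}{m^2+1}\Big(\frac{m}{m+1}\Big)^m\ge\frac{\gamma\nu'(\Phi)}{3(m^2+1)}\ge\frac{\beta\,\nu'(\Phi)}{((m+1)N)^3}. \]

Let $S\subseteq Y^n$ be the set of strings on whose $n$ labelings the players of $H$ win. By induction, $\Pr[S]\ge\val(\cG^{\otimes n})^N$. The players of $H'$ win whenever all $m+1$ sampled strings lie in $S$. By Lemma~\ref{lem:star}, applied to $Y^n$ with the product partitions, this has probability at least $\Pr[S]^{m+1}$.
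\end{proof}

\section{Reduction to \texorpdfstring{$k!$}{k!} Question Tuples}
\label{sec:reduce}

This section proves the following statement from the overview.
\reducethm*

Let $Q$ be the obstruction. Strategies for different connected components of $Q$ can be combined, so some component is itself an obstruction. We therefore assume that $Q$ is connected. In the next two subsections the players are ordered as $1,\dots,k$.

\subsection{Unfolding into a Tree}

Let $B$ be a power of $2$ with $q\le B<2q$, and put $\tau_r=B^r-1$ for $0\le r\le k$. We call the integers $1\le h\le\tau_k$ \emph{steps}. The \emph{color} $\col(h)$ of a step is the least $j$ such that $B^j$ does not divide $h$. Note that
\begin{equation}
\label{eq:color}
\col(h)\le r\quad\text{whenever } h\le\tau_r.
\end{equation}
The \emph{path} $P$ is obtained from disjoint edges $P_0,\dots,P_{\tau_k}$ by identifying, for each step $h$, the $\col(h)$-vertices of $P_{h-1}$ and $P_h$. Let $\tail_r$ be the set of vertices of the edges $P_h$ with $h\ge\tau_r$.

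The path is a gadget of cost $B^k$. Indeed, $\col(2^d+h)=\col(2^d-h)$ for $0<h<2^d$. So its first $2^{d+1}$ edges consist of the first $2^d$ edges and their mirror image, glued at one vertex.

\begin{lemma}
\label{lem:tree}
There are a gadget $T$ of cost at most $(2q^2)^k$, a labeling $\chi\colon T\to Q$, and homomorphisms $g_e\colon P\to T$, one for each edge $e$ of $Q$, such that:
\begin{enumerate}
\item $\chi(g_e(P_0))=e$.
\item If $e_j=e_j'$, then $g_e$ and $g_{e'}$ agree on $\tail_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call two edges of $Q$ \emph{$r$-adjacent} if they share a $j$-vertex for some $j\le r$, and call the resulting connected classes of edges \emph{$r$-components}. The $0$-components are single edges, and there is only one $k$-component. Fix a representative of each $r$-component, and let $\rho_r(e)$ be the representative of the one containing $e$.

For $r\in[k]$, the edges $\rho_{r-1}(e)$ and $\rho_r(e)$ are joined by a walk with at most $q-1$ moves between $r$-adjacent edges. The steps in $(\tau_{r-1},\tau_r]$ split into the $B-1$ blocks $[aB^{r-1},(a+1)B^{r-1})$ with $1\le a<B$, and each block contains every color in $[r]$. We can therefore follow the walk along this segment of $P$, making at most one move per block, at a step of the appropriate color, and staying put at the other steps. Choose the walk and its timing as a function of $\rho_{r-1}(e)$ alone. This gives labelings $\gamma_e\colon P\to Q$ with $\gamma_e(P_{\tau_r})=\rho_r(e)$, such that the restriction of $\gamma_e$ to $\tail_r$ depends only on the $r$-component of $e$.

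Let $T_0=P$, and let $T_r=\St(T_{r-1};\tail_r,\dots,\tail_r)$ with $q$ copies in total. We regard $P$ as contained in each $T_r$ through the central copies. By induction on $r$, we construct for each $r$-component $C$ a labeling $\chi_C\colon T_r\to Q$ and homomorphisms $g_e^r\colon P\to T_r$ for $e\in C$, such that:
\begin{enumerate}
\item[(a)] $\chi_C\circ g_e^r=\gamma_e$;
\item[(b)] $g_e^r$ is the inclusion on $\tail_r$;
\item[(c)] $g_e^r=g_{e'}^r$ on $\tail_j$ whenever $j\le r$ and $e,e'$ lie in the same $j$-component.
\end{enumerate}
For $r=0$, take $\chi_{\{e\}}=\gamma_e$ and let $g_e^0$ be the identity.

For $r\ge1$, the component $C$ contains at most $q$ many $(r-1)$-components $C'$. Label each copy of $T_{r-1}$ by one of the $\chi_{C'}$, using each of them at least once. By (a) and (b), $\chi_{C'}$ agrees on $\tail_r\subseteq\tail_{r-1}$ with $\gamma_e$ for $e\in C'$, and this restriction depends only on $C$. So the labelings glue to a labeling $\chi_C$. Fix one copy for each $C'$, and for $e\in C'$ let $g_e^r$ be $g_e^{r-1}$ followed by the inclusion of that copy. Then (a) is clear, and (b) holds because all copies share $\tail_r$. Property (c) is inherited for $j<r$ and follows from (b) for $j=r$.

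Take $T=T_k$, which has cost $B^kq^k$, with the labeling and maps constructed for $r=k$. The first assertion follows from (a). The second follows from (c), since edges with the same $j$-vertex lie in the same $j$-component.
\end{proof}

\subsection{Schedules and Approximate Agreement}

A \emph{round} is an ordered partition of $[k]$ into nonempty blocks. In a round, player $p$ \emph{sees} the players in its own block and in earlier blocks. A round with $b$ blocks has sign $(-1)^{k-b}$. We say that $j$ is \emph{hidden} in a round if the last block is $\{j\}$, or equivalently, if no other player sees $j$.

The rounds in which $j$ is not hidden are paired up as follows. If $\{j\}$ is a block, merge it with the next block. Otherwise, remove $j$ from its block and insert $\{j\}$ just before that block. Paired rounds have opposite signs, and each player other than $j$ sees the same set in both. Hence the sum of the signs of all rounds equals the sum over the rounds in which $k$ is hidden, which is the corresponding sum for $k-1$ players. By induction, it equals $1$.

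A \emph{schedule} is a sequence of rounds numbered $0,\dots,D$, and its sign is the product of their signs. Here $D$ is chosen so that $(1-1/k)^D\le1/\tau_k$. Let $\cZ$ be the set of schedules, and let $\cZ_j$ be the set of those in which $j$ is hidden in every round. For $z\notin\cZ_j$, obtain $z^j$ by applying the pairing to the last round in which $j$ is not hidden. Then $z\mapsto z^j$ is an involution of $\cZ\setminus\cZ_j$, and
\begin{equation}
\label{eq:signs}
\sgn(z^j)=-\sgn(z),\qquad\sum_{z\in\cZ}\sgn(z)=1.
\end{equation}

\begin{lemma}
\label{lem:clock}
There is a map $s\colon\cZ\to\{0,\dots,\tau_k\}$ such that for all $j\in[k]$:
\begin{enumerate}
\item If $z\notin\cZ_j$, then $P_{s(z)}$ and $P_{s(z^j)}$ have the same $j$-vertex.
\item If $z\in\cZ_j$, then the $j$-vertex of $P_{s(z)}$ lies in $\tail_j$.
\item If every player $p$ sees all players $r\ge p$ in round $0$ of $z$, then $s(z)=0$.
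\end{enumerate}
\end{lemma}
\begin{proof}
Fix a schedule $z$. For $1\le p\le r\le k$, player $p$ keeps a number $b_{p,r}\in[0,1]$. After round $0$, this number is $0$ if $p$ saw $r$ and $1$ otherwise. In each later round, $b_{p,r}$ is replaced by the average of the previous round's values $b_{p',r}$, over the players $p'\le r$ whom $p$ sees.

In any round, some player in $[r]$ is seen by all players in $[r]$, and its value has weight at least $1/k$ in each of their averages. So the diameter of $\{b_{1,r},\dots,b_{r,r}\}$ is multiplied by at most $1-1/k$ in each round after round $0$. The final values therefore satisfy
\begin{equation}
\label{eq:agree}
\tau_r\,|b_{p,r}-b_{p',r}|\le1\qquad\text{for all } p,p'\le r.
\end{equation}

Say that a step $h$ of color $p$ is \emph{passed} if the final values satisfy $\tau_rb_{p,r}\ge h$ for some $r\ge p$. Suppose this holds and $h\ge2$. Then $h\le\tau_r$, so $p'=\col(h-1)$ is at most $r$ by~\eqref{eq:color}, and $\tau_rb_{p',r}\ge h-1$ by~\eqref{eq:agree}. Thus $h-1$ is passed too. The passed steps therefore form an initial segment, and we let $s(z)$ be their number.

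For the first assertion, each player $p\ne j$ has the same values in $z$ and $z^j$ at the end of the modified round, and never sees $j$ afterwards. Its final values are therefore the same in both schedules. So every step that is passed in exactly one of $z$ and $z^j$ has color $j$, and such steps preserve the $j$-vertex.

For the second assertion, no player $p<j$ ever sees $j$, so $b_{p,j}=1$ throughout. By~\eqref{eq:color}, every step $h\le\tau_j$ of color other than $j$ is passed. Hence either $s(z)\ge\tau_j$, or $P_{s(z)}$ has the same $j$-vertex as $P_{\tau_j}$.

In the situation of the third assertion, all values are $0$ throughout, so no step is passed.
\end{proof}

\subsection{Combining All Orderings}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
Apply Lemmas~\ref{lem:tree} and~\ref{lem:clock} once for each ordering $\pi$ of the players, and mark the resulting objects with a superscript $\pi$. The schedules, their signs, the sets $\cZ_j$ and the involutions do not depend on the ordering. Let $T=\prod_\pi T^\pi$, a gadget of cost at most $N$. Let $\omega^\pi\colon T\to Q$ be the projection to $T^\pi$ followed by $\chi^\pi$.

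Apply Lemma~\ref{lem:derived} to $T$, with $\nu$ the law of $\omega^\pi$ for a uniformly random $\pi$, and put $\cG'=\cG[T,\tilde\nu]$. This game satisfies the required inequality between values, and each $\omega^\pi$ is a question tuple of $\cG'$ of probability at least $\beta N^{-3}/k!$. It remains to show that no strategy wins on all of them.

For an edge $e$ of $Q$ and a schedule $z$, define an edge of $T$ by
\[ y(e,z)=\Big(g_e^\pi\big(P^\pi_{s^\pi(z)}\big)\Big)_\pi. \]
It has three properties.
\begin{enumerate}
\item[(i)] If $z\notin\cZ_j$, then $y(e,z)_j=y(e,z^j)_j$. This follows from Lemma~\ref{lem:clock}(1).
\item[(ii)] If $z\in\cZ_j$ and $e_j=e_j'$, then $y(e,z)_j=y(e',z)_j$. This follows from Lemma~\ref{lem:clock}(2) and Lemma~\ref{lem:tree}(2).
\item[(iii)] There is $\pi$ with $\omega^\pi(y(e,z))=e$. To find it, list the players block by block, starting from the last block of round $0$. Each player then sees everyone listed after it, so Lemma~\ref{lem:clock}(3) and Lemma~\ref{lem:tree}(1) apply.
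\end{enumerate}

Suppose that a strategy for $\cG'$ wins on every $\omega^\pi$, and write $a(v,x)$ for the answer of the vertex $v$ to the question $x$. By (iii), the tuple $(a(y(e,z)_j,e_j))_{j\in[k]}$ lies in $\Acc(e)$ for every $e$ and $z$. Since $\cG$ is affine and the signs sum to $1$, the tuple with entries
\[ F_j(e)=\sum_{z\in\cZ}\sgn(z)\,a(y(e,z)_j,e_j) \]
also lies in $\Acc(e)$. By (i) and~\eqref{eq:signs}, the terms with $z\notin\cZ_j$ cancel in pairs. By (ii), the remaining terms depend on $e$ only through $e_j$. So $F_j(e)=f_j(e_j)$ for some function $f_j$. The strategy $(f_1,\dots,f_k)$ wins $\cG$ on all of $Q$, a contradiction.
\end{proof}

\section{Main Induction: Small Obstructions}
\label{sec:few}

We now prove the other statement used in the overview.
\fewthm*

\subsection{Writing a Constant Map as a Sum of Embeddings}

Call a homomorphism $\iota\colon H\to H^*$ \emph{split} if there is a homomorphism $\kappa\colon H^*\to H$ such that $\kappa\circ\iota$ is the identity. In that case any labeling $\phi$ of $H$ extends from the copy $\iota(H)$ to the labeling $\phi\circ\kappa$ of $H^*$.

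\begin{lemma}
\label{lem:skeleton}
Let $H$ be a gadget of height $h$ and cost $N$. There are a gadget $H^*$ of height $2h$ and cost at most $N^{4h}$, an edge $o$ of $H^*$, split homomorphisms $\iota_1,\dots,\iota_A\colon H\to H^*$ with $A\le N^2$, and signs $\lambda_a\in\{\pm1\}$, such that for every $j$ and every vertex $v$ in part $j$,
\begin{equation}
\label{eq:constant}
\sum_{a=1}^A\lambda_a\,\iota_a(v)=o_j
\end{equation}
as formal sums of vertices. In particular, $\sum_a\lambda_a=1$.
\end{lemma}
\begin{proof}
For a single edge, use the identity map. Suppose the data are given for $H$, with left inverses $\kappa_a$, and let $H'=\St(H;U_1,\dots,U_m)$. We abbreviate a pair $(a,c)\in[A]\times[m]$ as $ac$, and we let $a0$ stand for the index $0$.

Let $S$ be the star over $H^*$ along the $Am$ sets $\iota_a(U_c)$. Let $S^*$ be the star over $S$ along the same sets, placed in the central copy of $H^*$. Write $[\alpha,\alpha',x]$ for the vertex $x$ in copy $\alpha'$ of $H^*$ inside copy $\alpha$ of $S$. The identifications in $S^*$ are
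\[ [\alpha,ac,x]=[\alpha,0,x]\quad\text{and}\quad[ac,0,x]=[0,0,x]\qquad\text{for } x\in\iota_a(U_c). \]
For $a\in[A]$, $c\in[m]$ and $u\in\{0,c\}$, define maps $H'\to S^*$ by
\[ \iota_a^0([d,v])=[0,ad,\iota_a(v)],\qquad
\iota_a^{c,u}([d,v])=\begin{cases}[ac,ad,\iota_a(v)]&\text{if } d\ne c,\\ [0,au,\iota_a(v)]&\text{if } d=c.\end{cases} \]
They are well-defined homomorphisms by the displayed identifications. In particular, for $v\in U_c$ we have $[0,au,\iota_a(v)]=[0,0,\iota_a(v)]=[ac,0,\iota_a(v)]$.

To see that they are split, let $\bar\kappa_a\colon S\to H'$ send $[ad,x]$ to $[d,\kappa_a(x)]$, and send $[\alpha',x]$ to $[0,\kappa_a(x)]$ for every other index $\alpha'$. This is well defined because $\kappa_a(\iota_a(U_d))=U_d$. Applying $\bar\kappa_a$ on every copy of $S$ gives a left inverse of $\iota_a^0$. For $\iota_a^{c,u}$, apply $\bar\kappa_a$ on copy $ac$, and send $[\alpha,\alpha',x]$ to $[c,\kappa_a(x)]$ when $\alpha\ne ac$. The two rules overlap only at the vertices $[ac,0,x]$ with $x\in\iota_a(U_c)$, where they agree. The resulting map is a left inverse of $\iota_a^{c,u}$.

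The maps $\iota_a^{c,0}$ and $\iota_a^{c,c}$ agree on $[d,v]$ unless $d=c$. Hence
\[ \Big(\iota_a^0+\sum_{c=1}^m\big(\iota_a^{c,0}-\iota_a^{c,c}\big)\Big)([d,v])=[0,0,\iota_a(v)]. \]
Multiplying by $\lambda_a$ and summing over $a$ gives~\eqref{eq:constant} for $H'$, with $S^*$ in place of $H^*$ and with the central copy of $o$.

The gadget $H'$ has cost $N'=(m+1)N$, and we have used $A(2m+1)\le(N')^2$ maps. Each of the two new stars has $Am+1\le(N')^2$ copies, so $S^*$ has cost at most $(N')^{4(h+1)}$.
\end{proof}

\subsection{Making the Answers Consistent}

List the obstruction $\Omega$ as $\omega^1,\dots,\omega^R$, with repetitions if necessary. A \emph{representation} consists of a gadget $H$, a labeling $\phi\colon H\to\Omega$, and integer combinations $\sigma_1,\dots,\sigma_R$ of edges of $H$. We require that the coefficients of $\sigma_i$ sum to $1$ and that all its edges have label $\omega^i$. The representation is \emph{$r$-consistent} if
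\[ \partial_j\sigma_i=\partial_j\sigma_{i'}\qquad\text{whenever } i\le r,\ i'\le R\text{ and }\omega^i_j=\omega^{i'}_j. \]

\begin{lemma}
\label{lem:step}
Let $r\in[R]$. Suppose there is an $(r-1)$-consistent representation on a gadget of height $h\ge1$ and cost $N$. Then there is an $r$-consistent representation on a gadget of height $2h+1$ and cost at most $N^{7h}$.
\end{lemma}
\begin{proof}
Let $(H,\phi,\sigma_1,\dots,\sigma_R)$ be the given representation, and let $U$ be the set of vertices $v$ such that $\phi(v)$ is a vertex of $\omega^r$. Apply Lemma~\ref{lem:skeleton} to $H$, let $\kappa_a$ be a left inverse of $\iota_a$, and put
\[ H'=\St(H^*;\iota_1(U),\dots,\iota_A(U)). \]
This gadget has height $2h+1$ and cost at most $N^{4h}(N^2+1)\le N^{7h}$.

Give every edge of the central copy the label $\omega^r$, and label copy $a$ by $\phi\circ\kappa_a$. These labelings agree on $\iota_a(U)$ by the choice of $U$, so they define a labeling of $H'$. Let
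\[ \sigma_i'=\sum_{a=1}^A\lambda_a\,[a,\iota_a(\sigma_i)], \]
where the $a$-th term is placed in copy $a$. The edges of $\sigma'_i$ have label $\omega^i$, and its coefficients sum to $1$.

The combination $\partial_j\sigma_i'$ is obtained from $\partial_j\sigma_i$ by a linear map that does not depend on $i$. So all earlier equalities are preserved. Now suppose that $\omega^i_j=\omega^r_j$. Then every vertex of $\partial_j\sigma_i$ lies in $U$, so its image in copy $a$ is glued to the central copy. By~\eqref{eq:constant},
\[ \partial_j\sigma_i'=\sum_{a=1}^A\lambda_a\,[0,\iota_a(\partial_j\sigma_i)]=[0,o_j]. \]
This applies in particular to $i=r$, so the new representation is $r$-consistent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
A union of $R$ disjoint edges is a star over one edge along empty sets. Labeling these edges by $\omega^1,\dots,\omega^R$ gives a $0$-consistent representation of height $1$ and cost $R$. Apply Lemma~\ref{lem:step} for $r=1,\dots,R$. Before the $r$-th application the height is $2^r-1$, and $\prod_{r=1}^R(7\cdot2^r)\le2^{4R^2}$. We obtain an $R$-consistent representation $(H,\phi,\sigma_1,\dots,\sigma_R)$ of cost at most $N=R^{2^{4R^2}}$.

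Suppose that some answers $a(v)$ at the vertices of $H$ lie in $\Acc(\phi(e))$ on every edge $e$. By consistency, we may define $f_j(\omega^i_j)=a(\partial_j\sigma_i)$. The tuple $(f_j(\omega^i_j))_j$ is an integer combination of elements of $\Acc(\omega^i)$ with coefficients summing to $1$, so it lies in $\Acc(\omega^i)$. This contradicts the fact that $\Omega$ is an obstruction. Hence no answers win on the labeling $\phi$.

Apply Lemma~\ref{lem:derived} with $\nu$ concentrated on $\phi$. The game $\cG[H,\tilde\nu]^{\otimes n}$ is lost whenever $\phi$ is drawn in some copy, so
\[ \val(\cG^{\otimes n})^N\le(1-\beta N^{-3})^n\le\exp(-\beta N^{-3}n). \]
Since $N^4=\Lambda(R)$, the theorem follows.
\end{proof}

\section{A Polynomial Lower Bound}
\label{sec:lower}

\lowerthm*

Our starting point is the idea of Feige and Verbitsky~\cite{FV02}: in each copy the players report their questions from all copies, and one fortunate event wins every copy at once. The difficulty is to check such a report with one linear equation. We test that the report is sparse by adding noise, in the spirit of H{\aa}stad~\cite{Has01}. We also test that a linear sketch of the report, viewed as a function of the current question, lies in a code of small dimension. This leaves so few strategies for a single copy that a union bound defeats them all.

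\subsection{Testing Linear Codes}

Two words are \emph{$\theta$-close} if they differ in at most a $\theta$ fraction of positions. We use linear PCPs of proximity. These follow from the constant-query construction of Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan and their observation that it preserves linearity; see also~\cite{GS06}.

\begin{theorem}[{\cite[Sections 3 and 8.4]{BGHSV06}}]
\label{thm:pcpp}
For every $\theta>0$ there are constants $d$ and $\gamma_0>0$ with the following property. Every linear subspace $C\subseteq\F_2^M$ has a linear map $\mathsf{pf}\colon C\to\F_2^{M^{O_\theta(1)}}$ and a nonadaptive verifier that tosses $O_\theta(\log M)$ coins and reads $d$ bits of a pair consisting of a word and a proof. The verifier always accepts $(c,\mathsf{pf}(c))$ for $c\in C$. If the word is not $\theta$-close to an element of $C$, then it rejects every proof with probability at least $\gamma_0$.
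\end{theorem}

We need the following three-player form, which is derived in Appendix~\ref{app:tester}.

\begin{lemma}
\label{lem:tester}
For every $\theta>0$ there is $\gamma>0$ with the following property. For every linear subspace $C\subseteq\F_2^X$, there are a set $X'\supseteq X\cup\{\bot\}$ of size polynomial in $|X|$ and a distribution $\cE_C$ on $(X')^3$, giving probability at least $1/4$ to $(\bot,\bot,\bot)$, such that:
\begin{enumerate}
\item Each $c\in C$ extends to $X'$ so that $c(\bot)=0$ and $c(p_1)+c(p_2)+c(p_3)=0$ on the support of $\cE_C$.
\item If $g_1,g_2,g_3\colon X'\to\F_2$ satisfy $g_1(p_1)+g_2(p_2)+g_3(p_3)=0$ with probability at least $1-\gamma$ under $\cE_C$, then the word $(g_1(x)+g_1(\bot))_{x\in X}$ is $\theta$-close to an element of $C$.
\end{enumerate}
\end{lemma}

We take $\theta=10^{-3}$, and we fix one extension of each codeword.

\subsection{The Game}

Let $m$ be large, $K=m^3$ and $X=[K^4]$. We view the elements of $V=\F_2^{[K]\times X}$ as tables with $K$ rows. The \emph{weight} of a table is its number of nonzero entries. We fix three objects, each of which exists by a Chernoff bound and a union bound.

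\paragraph{The sketch.} There are $r_1,\dots,r_D\in V$, with $D=\Theta(K\log K)$, such that every nonzero $S\in V$ of weight at most $2K$ has $\langle r_w,S\rangle=1$ for at least a third of the indices $w$. Uniformly random tables work, since there are $2^{O(K\log K)}$ such $S$. Let $C\subseteq\F_2^X$ be the span of the all-ones word and the rows of $r_1,\dots,r_D$, so that $\dim C\le KD+1$.

Given $\mathbf c=(c_1,\dots,c_D)\in C^D$ and $x\in X$, at most one table $S$ of weight at most $K$ has $\langle r_w,S\rangle\ne c_w(x)$ for fewer than $D/6$ indices $w$. Call it $S_{\mathbf c}(x)$, and put $S_{\mathbf c}(x)=0$ if there is none. Let $L=DK^5$, and extend $r_w$ periodically to all $w\in[L]$.

\paragraph{The noise.} There are $\xi_1,\dots,\xi_L\in V$ with two properties. Every $S$ of weight greater than $K$ has $\langle\xi_w,S\rangle=1$ for at least a third of the indices $w$, and each position is nonzero in at most $2L/K$ of the $\xi_w$. To obtain them, set each entry to $1$ independently with probability $1/K$. For $S$ as above, $\Pr[\langle\xi_w,S\rangle=1]\ge(1-e^{-2})/2>0.4$, and there are at most $2^{K^5}=2^{o(L)}$ choices of $S$.

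\paragraph{The target table.} For $\zeta\in V$, let $\zeta^{-i}$ be $\zeta$ with row $i$ set to zero. There is a table $\zeta$ with no zero row such that, for all $i\in[K]$ and $\mathbf c\in C^D$,
\begin{equation}
\label{eq:random}
\Pr_{x\in X}\big[\zeta(i,x)=\langle\zeta^{-i},S_{\mathbf c}(x)\rangle\big]\le2/3.
\end{equation}
Indeed, row $i$ of a uniformly random table is independent of the other rows. So each of these conditions fails with probability $2^{-\Omega(K^4)}$, and there are $K|C|^D=2^{O(K^3\log^2K)}$ of them. We put $\zeta(i,\bot)=0$.

\paragraph{The verifier.} For $i\in[K]$, define a linear map $\Enc_i\colon V\to\F_2^{[3]\times[L]}$, with three blocks, by
\[ \Enc_i(S)(1,w)=\langle r_w,S\rangle,\qquad\Enc_i(S)(2,w)=\langle\xi_w,S\rangle,\qquad\Enc_i(S)(3,w)=\langle\zeta^{-i},S\rangle. \]
Let $\cE_i$ be the distribution that Lemma~\ref{lem:tester} gives for its image.

The verifier picks $i\in[K]$ uniformly. With probability $1/2$ it sets $x=\bot$ and draws $(p_1,p_2,p_3)\sim\cE_C$. Otherwise it picks $x\in X$ uniformly and sets $(p_1,p_2,p_3)=(x,\bot,\bot)$. In both cases,
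\begin{equation}
\label{eq:relation}
c(x)+c(p_1)+c(p_2)+c(p_3)=0\qquad\text{for all } c\in C.
\end{equation}
Independently of $(x,p_1,p_2,p_3)$, it chooses \emph{pointers} $w_1,w_2,w_3,w$ by one of three equally likely tests. Pointers that are not mentioned equal $\bot$.
\begin{itemize}
\item \emph{Encoding test:} draw $(w_1,w_2,w_3)\sim\cE_i$.
\item \emph{Sketch test:} pick $w\in[L]$ uniformly and set $w_1=(1,w)$.
\item \emph{Direct test:} pick $w_1\in\{2,3\}\times[L]$ uniformly.
\end{itemize}
For $s\in[3]$, player $s$ receives $(i,x,w_s)$ and player $3+s$ receives $(i,p_s,w)$. The target for the sum of the six answers is $\zeta(i,x)$ if $w_1\in\{3\}\times[L]$ and $w_2=w_3=\bot$, and it is $0$ otherwise. The encoding test always has target $0$: since $\zeta^{-i}\ne0$, no equation of $\cE_i$ says that an entry of the third block vanishes.

This defines a $6$-\XOR{} game $\cG$ over $\Z_2$ with $m^{O(1)}$ question tuples.

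\subsection{Winning Many Copies}

\begin{lemma}
\label{lem:complete}
We have $\val(\cG^{\otimes m})\ge1/2-3/m$.
\end{lemma}
\begin{proof}
Mark the verifier's choices in copy $\ell$ with a superscript $\ell$. Players $1,2,3$ all know the table $S$ that is the sum of the unit tables at the positions $(i^\ell,x^\ell)$ with $x^\ell\ne\bot$. In copy $\ell$, each of them answers with the entry of the extension of $\Enc_{i^\ell}(S)$ at their pointer. Player $3+s$ answers $0$ to the pointer $\bot$. To a pointer $w\in[L]$, this player answers $\sum_{\ell=1}^m r_w(i^\ell,p_s^\ell)$, using the extensions of the rows of $r_w$.

All encoding tests are passed. All sketch tests are passed by~\eqref{eq:relation}, summed over the copies. The table $S$ has weight at most $m$, so a direct test in the second block fails with probability at most $2m/K$. Hence some such test fails with probability at most $2m^2/K=2/m$.

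The indices $i^\ell$ are distinct except with probability at most $m^2/K=1/m$. When they are distinct, all direct tests in the third block are passed provided that $\sum_\ell\zeta(i^\ell,x^\ell)=0$. The terms of this sum are independent, and each vanishes with probability at least $1/2$. So the sum vanishes with probability at least $1/2$.
\end{proof}

\subsection{Losing One Copy}

\begin{lemma}
\label{lem:sound}
There is an absolute constant $\eps_0>0$ such that $\val(\cG)\le1-\eps_0$.
\end{lemma}
\begin{proof}
Suppose that a strategy loses with probability at most $\eps_0$, where $\eps_0$ is small in terms of the constants $\theta$ and $\gamma$. Fix a value of $i$ conditioned on which this remains true, and drop $i$ from the players' questions.

Subtract from each answer the answer that the same player would give if their pointer were $\bot$. All pointers equal $\bot$ with probability at least $1/12$, independently of $(x,p_1,p_2,p_3)$, and the target is then $0$. So the new strategy $g_1,\dots,g_6$ loses with probability at most $13\eps_0$, and it answers $0$ to the pointer $\bot$. For small enough $\eps_0$, Markov's inequality and Lemma~\ref{lem:tester} give three facts.
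\begin{enumerate}
\item All but a $\theta$ fraction of $x\in X$ are \emph{good}, meaning that $g_1(x,\cdot)$ is $\theta$-close on $[3]\times[L]$ to $\Enc_i(S_x)$ for some table $S_x$, and that the direct test at $x$ is passed with probability at least $1-\theta$.
\item For all but a $\theta$ fraction of $w\in[L]$, the word $g_4(\cdot,w)$ is $\theta$-close on $X$ to an element of $C$. This uses the sketch test with $x=\bot$. For fixed $w$, the answer of player $1$ in that test is a constant, which we add to $g_5(\cdot,w)$ before applying the lemma. Recall also that $C$ contains the constant words.
\item For all but a $\theta$ fraction of $(x,w)\in X\times[L]$, the sketch test is passed, that is,
\[ g_1(x,(1,w))=g_4(x,w)+g_5(\bot,w)+g_6(\bot,w). \]
\end{enumerate}

For good $x$, the word $\Enc_i(S_x)$ differs from the targets of the direct test on at most a $5\theta$ fraction of each of the last two blocks. By the choice of the noise, $S_x$ has weight at most $K$. Since the third block is constant, $\langle\zeta^{-i},S_x\rangle=\zeta(i,x)$.

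By the second and third facts, there are words $c_w\in C$ with $g_1(x,(1,w))=c_w(x)$ for all but a $3\theta$ fraction of pairs $(x,w)$. Together with the first fact, this gives
\[ \Pr_{x\in X,\,w\in[L]}\big[x\text{ is not good, or }\langle r_w,S_x\rangle\ne c_w(x)\big]\le7\theta. \]
The same bound holds with $w$ restricted to some period of length $D$. Let $\mathbf c\in C^D$ list the words $c_w$ of that period. By Markov's inequality, all but a $42\theta$ fraction of $x\in X$ are good and have fewer than $D/6$ disagreements in this period. For these $x$ we have $S_x=S_{\mathbf c}(x)$, and hence $\zeta(i,x)=\langle\zeta^{-i},S_{\mathbf c}(x)\rangle$. Since $42\theta<1/3$, this contradicts~\eqref{eq:random}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Given a large $q$, choose $m=q^{\Omega(1)}$ so that $\cG$ has at most $q$ question tuples. Since $\val(\cG^{\otimes n})$ is nonincreasing in $n$, Lemmas~\ref{lem:complete} and~\ref{lem:sound} give the theorem for $k=6$. For larger $k$, add players who always receive the same question. This changes none of the values.
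\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:tester}}
\label{app:tester}

\begin{proof}
Start with the verifier of Theorem~\ref{thm:pcpp}. For each outcome of its coins, the bits read from the pairs $(c,\mathsf{pf}(c))$ range over a subspace $W\subseteq\F_2^d$, all of whose elements are accepted. Replace the verifier's decision by a uniformly random parity check from $W^\perp$. Whenever the original verifier rejects, this check fails with probability $1/2$.

Write the check as $g(v_1)+\dots+g(v_d)=0$, where unused positions are replaced by a new symbol $\bot$ with $g(\bot)=0$. For each outcome of the coins and each check, introduce new variables $y_1,\dots,y_{d-1}$ for the partial sums, and put $y_0=y_d=\bot$. Let $X'$ consist of $X$, the proof positions, $\bot$, and all the new variables. Let $\cE^0$ be the law of $(y_{h-1},v_h,y_h)$ for a random check and a uniform $h\in[d]$.

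Every codeword extends to $X'$ so that it vanishes at $\bot$ and sums to zero on all these triples. On the other hand, suppose that $g(\bot)=0$ and that $g|_X$ is not $\theta$-close to an element of $C$. Then $g$ has nonzero sum on a triple from $\cE^0$ with probability at least $\gamma_0/(2d)$.

To sample from $\cE_C$, draw $(p_1,p_2,p_3)\sim\cE^0$ and output one of
\[ (p_1,p_2,p_3),\qquad(p_2,p_2,\bot),\qquad(p_3,\bot,p_3),\qquad(\bot,\bot,\bot) \]
uniformly at random. The first assertion of the lemma is immediate.

For the second, take $\gamma=\gamma_0/(10d)$. As $\gamma<1/4$, we have $g_1(\bot)+g_2(\bot)+g_3(\bot)=0$. Replacing each $g_s$ by $g_s+g_s(\bot)$ therefore changes none of the sums, so we may assume that $g_s(\bot)=0$ for all $s$. If the equations of the first three triples hold, then $g_1(p_1)+g_1(p_2)+g_1(p_3)=0$. Hence $g_1$ has nonzero sum on a triple from $\cE^0$ with probability at most $4\gamma<\gamma_0/(2d)$. It follows that $g_1|_X$ is $\theta$-close to an element of $C$.
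\end{proof}

\end{document}
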